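\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Counterexamples to Ivrii's conjecture in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension we construct a negatively curved ball with strictly convex boundary whose billiard has an open set of periodic orbits and whose spectrum violates the two-term Weyl law. Both phenomena also occur for $C^\infty$-small perturbations of the hyperbolic and Euclidean metrics. On negatively curved oriented surfaces, the possible periods of such open sets are exactly $n\ge 3$.
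\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact $d$-dimensional Riemannian manifold with smooth boundary, and let $N(\lambda)$ count the eigenvalues not exceeding $\lambda^2$ of its Dirichlet or Neumann Laplacian. Weyl \cite{weyl} predicted for Euclidean domains that
\begin{equation}\label{weyl}
N(\lambda)=a_d\operatorname{vol}(\Omega)\lambda^d\mp b_d\operatorname{vol}(\partial\Omega)\lambda^{d-1}+o(\lambda^{d-1}).
\end{equation}
Ivrii \cite{ivrii} proved \eqref{weyl}, for an arbitrary metric, provided that almost no billiard orbit in $\Omega$ is periodic. He expected this hypothesis to be automatic in flat space.

\begin{conjecture}[Ivrii]
In a smooth bounded Euclidean domain, the periodic points of the billiard map form a null set.
\end{conjecture}

Period 3 was settled in the plane by Rychlik \cite{rychlik}, with other proofs by Stojanov \cite{stojanov} and Wojtkowski \cite{wojtkowski}, and in all dimensions by Vorobets \cite{vorobets}. Period 4 in the plane is due to Glutsyuk and Kudryashov \cite{gk}. A proof for all periods in the plane is given in the recent preprint \cite{plane}.

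The same statement makes sense for curved metrics; see the survey of Gutkin \cite{gutkin}. It fails on the sphere, even for convex tables. The results known to us in negative curvature point the other way. Blumen, Kim, Nance and Zharnitsky \cite{bknz} proved it for period 3 in the hyperbolic plane. Gonz\'alez \cite{gonzalez} showed that, among simply connected surfaces of constant curvature, only the sphere carries an open set of periodic orbits with geodesic walls. On a closed manifold of nonpositive curvature, B\'erard \cite{berard} obtained the Weyl remainder $O(\lambda^{d-1}/\log\lambda)$. As far as we know, the following was open, already for surfaces and period 3.

\begin{question}\label{question}
Do Ivrii's conjecture and formula \eqref{weyl} hold when the sectional curvature is nonpositive, at least if the boundary is strictly convex?
\end{question}

We show that the answer is no. In section 2 we prove two theorems valid in all dimensions.

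\begin{theorem}\label{convex}
Let $d\ge2$ and let $n\ge4$ be even. The closed $d$-dimensional ball has a smooth metric of negative sectional curvature, with strictly convex boundary, for which the set of $n$-periodic points has nonempty interior.
\end{theorem}

Throughout, \emph{smooth} means $C^\infty$, \emph{strictly convex} means that the second fundamental form is positive definite, and \emph{$n$-periodic} refers to the least period of the billiard map.

\begin{theorem}\label{perturb}
Let $d\ge2$ and let $(M,g_0)$ be $\HH^d$ or $\R^d$. There are a smooth domain $\Omega\subset M$, diffeomorphic to a closed ball, and metrics $g_j$ on $M$ such that:
\begin{enumerate}
\item $g_j=g_0$ outside a fixed compact set, and $g_j\to g_0$ in $C^\infty$;
\item $g_j$ has negative sectional curvature on $\Omega$;
\item the set of periodic points of the billiard in $(\Omega,g_j)$ has nonempty interior.
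\end{enumerate}
For $M=\HH^2$ the domain can be taken strictly convex.
\end{theorem}

So no pinching condition helps, and the planar theorem of \cite{plane} does not survive small perturbations of the metric. In section 3 we determine the possible periods on surfaces, and show that periodic points can take up most of the phase space.

\begin{theorem}\label{surfaces}
\begin{enumerate}
\item On a compact oriented surface of nonpositive curvature with smooth boundary, the points of period $1$ or $2$ form a null set.
\item For every $n\ge3$ and $\eps>0$ there is a disc with strictly convex boundary and curvature $|K+1|<\eps$ whose set of $n$-periodic points has nonempty interior.
\item For every $\eps>0$ there is a negatively curved disc with strictly convex boundary in which periodic points carry more than $1-\eps$ of the normalized invariant measure.
\end{enumerate}
\end{theorem}

Periodic orbits do not by themselves contradict \eqref{weyl}, so in section 4 we turn to the spectrum.

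\begin{theorem}\label{clusters}
For each example constructed in Theorems \ref{convex} and \ref{perturb} there are a constant $C$ and an arithmetic progression $\lambda_k\to\infty$ with the following property. For large $k$, the Dirichlet and Neumann Laplacians each have at least $C^{-1}\lambda_k^{d-1}$ eigenvalues in $[\lambda_k^2-C,\lambda_k^2+C]$. In particular \eqref{weyl} fails, whatever the coefficients are.
\end{theorem}

On an open set of periodic points the differential of the return map is the identity. This differential is a product of Jacobi transfer matrices and of shears coming from the reflections. To exclude small periods we follow a half-line through the product, as Sharipova \cite{sharipova} did for outer billiards. For larger periods a focusing boundary can turn the half-line far enough, and the difficulty is to make the whole nonlinear map the identity. For this we use metrics with separated variables, in which one coefficient is a Stieltjes transform of the other.

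Billiards with separated variables were studied by Popov and Topalov \cite{pt}. Prescribing periods through Abel-type integrals is classical in the theory of manifolds with closed geodesics; see Besse \cite{besse} and, for Liouville metrics, Kiyohara \cite{kiyohara}. Treschev \cite{treschev} proposed making a billiard map conjugate to a rotation near a 2-periodic orbit, for the flat metric and irrational angles.

\section{Ivrii's conjecture for negatively curved balls}

The phase space of the billiard in $\Omega$ is the set of inward unit vectors at $\partial\Omega$. The billiard map $F$ follows the geodesic to the next boundary point and reverses the normal component of the velocity. It preserves the symplectic volume $\mu$ of the unit ball bundle of $T^*\partial\Omega$, and it is defined and smooth on an open set of full measure.

\subsection{A family of periodic cavities}

Fix an integer $q\ge2$, an interval $I=[\theta_-,\theta_+]$ of length $\pi/q$, and a smooth positive function $X$ on a neighborhood of $I$. Denote by $\langle\,\cdot\,\rangle$ the average over $I$, and put
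\[
A(z)=\Bigl\langle\frac{X}{X-z}\Bigr\rangle\quad(z<\min_I X),\qquad L=\int_I X\,d\theta .
\]
Let $x\in\R^{d-1}$, $r=|x|$, and let $d\omega^2$ be the metric of the unit sphere $S^{d-2}$. For $r^2<\min_IX$ define
\begin{equation}\label{metric}
g=(X-r^2)\bigl(X\,d\theta^2+A(r^2)^2dr^2\bigr)+Xr^2\,d\omega^2 ,
\end{equation}
where the last term is absent if $d=2$. In Cartesian coordinates,
\begin{equation}\label{cartesian}
g=X(X-r^2)\,d\theta^2+X|dx|^2+\frac{(X-r^2)A(r^2)^2-X}{r^2}\,(x\cdot dx)^2 .
\end{equation}
Since $A(0)=1$, the metric is smooth across the \emph{axis} $x=0$. The axis is a geodesic of length $L$. We call the hypersurfaces $\theta=\theta_\pm$ the \emph{mirrors}.

We say that $\Omega$ \emph{contains a $q$-cavity} if, for some $X$ and some $r_0>0$ with $r_0^2<\min_IX$, an open subset of $\Omega$ is isometric to $I\times\{r<r_0\}$ with the metric \eqref{metric}, the mirrors being part of $\partial\Omega$.

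Let $p_\theta$ and $p$ be the momenta conjugate to $\theta$ and $x$, and let $p_r$ be the radial part of $p$. Set
\[
m=|x\wedge p|,\qquad c=\frac{p_r^2}{A(r^2)^2}+\frac{m^2}{r^2}+r^2,\qquad P(z)=z^2-cz+m^2 ,
\]
so that $m=0$ if $d=2$. The function $c=|x|^2+|p|^2-(1-A^{-2})(x\cdot p)^2/r^2$ is smooth. It is rotationally invariant, hence Poisson commutes with $m^2$. Also $c\ge r^2$ and $c\ge2m$. Multiplying the unit speed condition by $X-r^2$ gives
\[
\frac{p_\theta^2}{X}+\frac{p_r^2}{A^2}+m^2\Bigl(\frac1{r^2}-\frac1X\Bigr)=X-r^2,
\qquad\text{that is,}\qquad p_\theta^2=P(X).
\]

Suppose $c<\min_IX$. Then $P(X)>0$ on $I$, and $P$ has roots $0\le z_1\le z_2\le c$. Define the longitudinal and radial actions
\[
S(c,m)=\int_I\sqrt{P(X)}\,d\theta,\qquad
R(c,m)=\int_{\sqrt{z_1}}^{\sqrt{z_2}}|p_r|\,dr=\int_{z_1}^{z_2}A(z)\sqrt{-P(z)}\,\frac{dz}{2z}.
\]
The function $A$ was chosen to make them linearly related.

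\begin{lemma}\label{identity}
For $0\le 2m\le c<\min_IX$ we have $\;qS+2R+\pi m=qL$.
\end{lemma}

\begin{proof}
We have $A(z)/z=1/z+\langle 1/(X-z)\rangle$. Since $z_1+z_2=c$ and $z_1z_2=m^2$, two elementary integrals give, for $w>z_2$,
\[
\int_{z_1}^{z_2}\frac{\sqrt{-P(z)}}{z}\,dz=\pi\Bigl(\frac c2-m\Bigr),\qquad
\int_{z_1}^{z_2}\frac{\sqrt{-P(z)}}{w-z}\,dz=\pi\Bigl(w-\frac c2-\sqrt{P(w)}\Bigr).
\]
Put $w=X(\theta)$, average over $I$, and add. We obtain
\[
2R=-\pi m+\pi\langle X\rangle-\pi\bigl\langle\sqrt{P(X)}\bigr\rangle=-\pi m+qL-qS. \qedhere
\]
\end{proof}

\begin{proposition}\label{periodic}
If $\Omega$ contains a $q$-cavity, then $F^{2q}$ fixes every phase point on the mirrors with $c<r_0^2$. The set of $2q$-periodic points has nonempty interior.
\end{proposition}

\begin{proof}
Consider a geodesic leaving a mirror with $c<r_0^2$, and use $\pm\theta$ as time. In either direction of travel, $(x,p)$ evolves under the time-dependent Hamiltonian $-\sqrt{P(X(\theta))}$. This is a function of $c$ and $m^2$, so both are conserved. Hence $r^2\le c<r_0^2$ and $p_\theta\neq0$ along the geodesic, and it reaches the other mirror inside the cavity.

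The Hamiltonians at different times commute, and reflection does not change $(x,p)$. Therefore $F$ exchanges the mirrors and acts on $(x,p)$ by the time-one map $\Phi$ of $-S$. By Lemma \ref{identity}, $\Phi$ is the time-$\pi/q$ map of the smooth function
\begin{equation}\label{action}
\mathcal J=\frac q\pi(L-S)=\frac{2R}{\pi}+m .
\end{equation}

We claim that the flow of $\mathcal J$ is $2\pi$-periodic. For $d=2$, the area enclosed by a level curve of $c$ is $4R=2\pi\mathcal J$, so $\mathcal J$ is the action variable. For $d\ge3$, assume first that $0<2m<c$. The vectors $x$ and $p$ remain in the plane they span. In that plane $R/\pi$ and $m$ are the action variables of the rotationally invariant Hamiltonian $c$. Their flows commute and are $2\pi$-periodic, and $\mathcal J$ is an integer combination of them. The remaining points follow by continuity. Thus $\Phi^{2q}=\mathrm{Id}$, and $F^{2q}=\mathrm{Id}$ on $\{c<r_0^2\}$.

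Near the origin $\mathcal J=(|x|^2+|p|^2)/2+\dots$, so $d\Phi(0)$ rotates each plane $(x_i,p_i)$ by $\pi/q$. For $0<k<2q$ the origin is then an isolated fixed point of $\Phi^k$. All nearby points other than the origin have least period $2q$.
\end{proof}

\subsection{The strictly convex case}

Write $y=X^{-1/2}$, with primes denoting derivatives in $\theta$.

\begin{lemma}\label{curvature}
At a point of the axis, the planes tangent to the axis and, for $d\ge3$, the planes orthogonal to it have sectional curvatures
\[
K_1=y^3(y''+y),\qquad K_2=y^2\bigl(2\langle y^2\rangle-y^2-y'^2\bigr).
\]
Every other sectional curvature there lies between $K_1$ and $K_2$. The principal curvatures of the mirror $\theta=\theta_\pm$ at the axis all equal $\mp yy'(\theta_\pm)$, with the convention that convex means positive.
\end{lemma}

\begin{proof}
Restricting $x$ to a line through the origin gives a totally geodesic surface, since it is the fixed set of an isometry. With $du=\sqrt X\,d\theta$, $dv=A\,dx$ and $\Lambda=X-x^2$, its metric and curvature are
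\begin{equation}\label{gauss}
\Lambda\,(du^2+dv^2),\qquad K=-\frac1{2\Lambda}(\partial_u^2+\partial_v^2)\log\Lambda .
\end{equation}
At $x=0$ we have $\partial_u^2\log\Lambda=-2yy''$ and $\partial_v^2\log\Lambda=-2y^2$. This gives $K_1$.

Since $A'(0)=\langle y^2\rangle$, the slice $\theta=\mathrm{const}$ has the metric
\[
X\Bigl[\bigl(1+(2\langle y^2\rangle-y^2)r^2+O(r^4)\bigr)dr^2+r^2d\omega^2\Bigr].
\]
Its intrinsic curvature at $x=0$ is $y^2(2\langle y^2\rangle-y^2)$. By \eqref{cartesian}, its principal curvatures there, for the normal $X^{-1}\partial_\theta$, equal $X'/(2X^2)=-yy'$. The Gauss equation gives $K_2$.

Finally, any plane is spanned by $e_1$ and $e_0\cos\alpha+e_2\sin\alpha$, where $e_0,e_1,e_2$ are orthonormal and $e_0$ is tangent to the axis. The isometry $x\mapsto-x$ kills the mixed curvature term. So the curvature of this plane is $K_1\cos^2\alpha+K_2\sin^2\alpha$.
\end{proof}

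To complete a cavity to a table we use the standard rounding of convex corners.

\begin{lemma}\label{round}
Let $D$ be a compact domain with strictly convex faces, which near each component of its corner set has the form $\{\varphi_1\le0,\ \varphi_2\le0\}$ with independent $d\varphi_1,d\varphi_2$. Then the corners can be smoothed, within any neighborhood of them, so that the boundary is strictly convex.
\end{lemma}

\begin{proof}
Replacing $\varphi_i$ by $e^{C\varphi_i}-1$ with $C$ large, we may assume that both Hessians are positive definite near the corner. Take a smooth convex function $\psi$ with $\psi(s)=|s|$ outside a small interval. Replace $\max(\varphi_1,\varphi_2)$ by
\[
\varphi=\tfrac12\bigl(\varphi_1+\varphi_2+\psi(\varphi_1-\varphi_2)\bigr).
\]
Since $|\psi'|\le1$ and $\psi''\ge0$, we have $d\varphi\ne0$, and the Hessian of $\varphi$ is positive definite.
\end{proof}

\begin{lemma}\label{tube}
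Suppose that the sectional curvatures of \eqref{metric} are negative at all points of the axis, and that $y'(\theta_+)<0<y'(\theta_-)$. Then every neighborhood of the axis contains a smooth ball with strictly convex boundary which contains a $q$-cavity.
\end{lemma}

\begin{proof}
Extend the axis slightly beyond $I$ and let $\varrho$ be the distance to it. For small $\delta$ the tube $\varrho=\delta$ is strictly convex, because the curvature is negative. By Lemma \ref{curvature} the mirrors are strictly convex inside this tube. They meet it transversally, because they are orthogonal to the axis. Apply Lemma \ref{round} to the solid cylinder $\{\theta\in I,\ \varrho\le\delta\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $q=n/2$, $\theta_0=\pi/(2q)$ and $I=[-\theta_0,\theta_0]$. It suffices to find a smooth even function $y$, positive on $I$, with
\begin{equation}\label{conditions}
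y''+y<0,\qquad 2\langle y^2\rangle<y(0)^2 .
\end{equation}
Indeed, $K_1<0$ by the first inequality. Also $y''<0$, so $y'<0$ on $(0,\theta_0]$, and there
\[
(y^2+y'^2)'=2y'(y''+y)>0 .
\]
Thus $y^2+y'^2\ge y(0)^2$ on $I$, and $K_2<0$ by the second inequality. The curvature is then negative near the axis, and Lemma \ref{tube} and Proposition \ref{periodic} apply.

Take
\[
y=\alpha\cos\theta-h(\theta),\qquad h=\sqrt{\sin^2\theta+\eta^2\cos^2\theta}.
\]
For $\eta>0$ we have $y''+y=-\eta^2/h^3<0$. In the limiting case $\eta=0$, $\alpha=\tan\theta_0$ we get $y=\sin(\theta_0-|\theta|)/\cos\theta_0$, and
\[
\frac{2\langle y^2\rangle}{y(0)^2}=\frac{1-\theta_0^{-1}\sin\theta_0\cos\theta_0}{\sin^2\theta_0}<1,
\]
because $\theta_0<\tan\theta_0$. Choose $\alpha$ slightly larger than $\tan\theta_0$, and then $\eta>0$ small. Then $y>0$ on $I$ and \eqref{conditions} holds.
\end{proof}

\begin{remark}
The metric just constructed is real analytic. Only the boundary is merely smooth.
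\end{remark}

\subsection{Perturbations of constant curvature}

When $q$ is large, the metrics \eqref{metric} approximate any warped product with flat fibers.

\begin{lemma}\label{limit}
Let $f$ be a smooth positive function on $\R$, and let $g^f=dt^2+f(t)^2|d\xi|^2$ on $\R\times\R^{d-1}$. On any compact set there are metrics $g^f_q$, defined for large $q$ and converging to $g^f$ in $C^\infty$, for which $[0,1]\times\{|\xi|<1\}$ is a $q$-cavity.
\end{lemma}

\begin{proof}
Define $\eps$ by $\eps\int_0^1f^{-2}dt=\pi/q$, and set
\[
X=f^2/\eps,\qquad d\theta=dt/X,\qquad x=\sqrt\eps\,\xi .
\]
The interval $0\le t\le1$ has $\theta$-length $\pi/q$. With $\sigma=|\xi|^2$, formula \eqref{cartesian} becomes
\[
g^f_q=\Bigl(1-\frac{\eps^2\sigma}{f^2}\Bigr)dt^2+f^2|d\xi|^2
+f^2\,\frac{(1-\eps^2\sigma f^{-2})\,a^2-1}{\sigma}\,(\xi\cdot d\xi)^2,
\]
where
\[
a=\int_0^1\frac{dt}{f^2-\eps^2\sigma}\Big/\int_0^1\frac{dt}{f^2}.
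\]
Here $a$ is a fixed analytic function of $\eps^2\sigma$, equal to $1$ at zero. Hence $g_q^f-g^f=O(\eps^2)$, with all derivatives, on compact sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perturb}]
Let $\Omega$ be the cylinder $[0,1]\times\{|\xi|\le2\}$ with smoothed edges. Let $0\le\chi\le1$ be a smooth compactly supported function equal to $1$ near $\Omega$. We use metrics of the form
\[
g_0+\chi\,(g^f_q-g_0).
\]
They satisfy (3) by Proposition \ref{periodic}.

For $\HH^d$ take $f=e^t$, so that $g^f=g_0$ in horospherical coordinates, and let $q\to\infty$. Properties (1) and (2) follow from Lemma \ref{limit}.

For $\R^d$ take $f=e^{t/j}$, so that $g^f$ has curvature $-j^{-2}$ and tends to the flat metric as $j\to\infty$. Choose $q=q(j)$ so large that $g_q^f$ is negatively curved on $\Omega$ and is $1/j$-close to $g^f$ in $C^j$ on the support of $\chi$.

For $\HH^2$ we may instead take $f=\cosh(t-\frac12)$. Again $g^f=g_0$, and now both curves $t=0$ and $t=1$ are strictly convex. Intersect the strip between them with a large geodesic disc centered at $(\frac12,0)$, and obtain $\Omega$ from Lemma \ref{round}. Its boundary stays strictly convex for large $q$.
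\end{proof}

\begin{remark}
Arclength on the axis is $dt=d\theta/y^2$, and Lemma \ref{curvature} gives $\int(K_2-K_1)\,dt=\varkappa_++\varkappa_-$, where $\varkappa_\pm$ are the curvatures of the mirrors. This is a form of the Petzval condition of optics. For $d\ge3$ it prevents a cavity with two strictly convex mirrors from having constant curvature along the axis.
\end{remark}

\begin{question}
For $d\ge3$, are there strictly convex examples with curvature arbitrarily close to $-1$? Are there negatively curved examples with an open set of 3-periodic points?
\end{question}

\section{Ivrii's conjecture for surfaces}

The four subsections below together prove Theorem \ref{surfaces}.

\subsection{The cases $n=1$ and $n=2$}

We use the description of $dF$ by Jacobi fields \cite{wojtkowski}. Along an orbit choose a unit normal $\nu$, parallel on each chord and reflected together with the velocity. A transversal Jacobi field $J\nu$ satisfies $J''+KJ=0$ on the chords. At a reflection, $(J,J')$ is multiplied by the shear
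\[
\begin{pmatrix}1&0\\-2\varkappa/\sin\alpha&1\end{pmatrix},
\]
where $\varkappa$ is the curvature of the boundary and $\alpha$ is the angle between the orbit and the boundary. On an oriented surface, $\nu$ returns to $(-1)^n\nu$ along an $n$-periodic orbit.

Suppose that the fixed points of $F^n$ have positive measure. At a density point of this set, $dF^n=\mathrm{Id}$. So the solution starting at the boundary with $(J,J')=(0,1)$ must return as $(0,(-1)^n)$.

Since $K\le0$, a nonzero solution vanishes at most once on each closed chord. Thus $J>0$ at the end of the first chord, which excludes $n=1$. The shear does not change $J$, so the second chord starts with $J>0$. If it ends with $J=0$, this is its only zero, and $J'<0$ there. The last shear fixes such a vector, which excludes $n=2$. This proves part (1).

\subsection{Even periods}

Let $n=2q\ge4$, $I=[-\frac{\pi}{2q},\frac{\pi}{2q}]$ and $y^2=1+\sqrt2\cos2\theta$. A direct calculation gives $y^3(y''+y)=-1$, and $y'(\theta_+)<0<y'(\theta_-)$. By Lemma \ref{curvature} the curvature equals $-1$ on the axis. Apply Lemma \ref{tube} in a neighborhood of the axis where $|K+1|<\eps$, and then Proposition \ref{periodic}. This proves part (2) for even $n$.

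\subsection{Odd periods}

Let $n=2k+1$ with $k\ge1$. We first find a hyperbolic table where the return map is a shear whose coefficient has a double zero. Then we correct the metric.

Consider the half-plane $\operatorname{Re}\zeta>0$ with the hyperbolic metric $|d\zeta|^2/(\operatorname{Re}\zeta)^2$. In the elliptic coordinates $\zeta=\cosh(u+iv)$, $u\ge0$, $|v|<\pi/2$, this metric is
\[
(\tanh^2u+\tan^2v)(du^2+dv^2).
\]
Let $D=\{u\le u_1,\ |v|\le v_1\}$, where $\sinh u_1=1$ and $v_1\in(0,\pi/2)$ is to be chosen. It is bounded by an arc of an ellipse and an arc of a confocal hyperbola, which meet at two right angles.

Put $X=\tanh^2u$, so that $X=\frac12$ on the ellipse. We consider the metrics
\begin{equation}\label{liouville}
(X+\tan^2v)\bigl(w(X)^2dX^2+dv^2\bigr),
\end{equation}
where $w>0$ is smooth and agrees near $X=0$ with $w_0=\bigl(2\sqrt X(1-X)\bigr)^{-1}$. The choice $w=w_0$ gives the hyperbolic metric. For each such $w$ both arcs are strictly convex, since they are coordinate curves and the conformal factor has positive outward derivative on them.

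Let $t$ be arclength and define a new time by $dt=(X+\tan^2v)\,d\tau$. The geodesic equations separate:
\[
\Bigl(w\frac{dX}{d\tau}\Bigr)^2=X-c,\qquad\Bigl(\frac{dv}{d\tau}\Bigr)^2=c+\tan^2v .
\]
The constant $c$ is preserved by reflections. For $0<c<\frac12$, the coordinate $X$ oscillates between the turning point $c$ and the ellipse, while $v$ bounces between $\pm v_1$. The two periods are
\[
T_1(c)=2\int_c^{1/2}\frac{w(X)\,dX}{\sqrt{X-c}},\qquad
T_2(c)=2\int_{-v_1}^{v_1}\frac{dv}{\sqrt{c+\tan^2v}} .
\]
If $T_1(c)=kT_2(c)$, every orbit with this value of $c$ that misses the corners closes up after one reflection in the ellipse and $2k$ in the hyperbola. Its least period is then $n$.

\begin{lemma}\label{double}
There are $v_1\in(0,\pi/2)$ and $c_0\in(0,\frac12)$ such that, for $w=w_0$, the function $E=kT_2-T_1$ satisfies $E(c_0)=E'(c_0)=0$.
\end{lemma}

\begin{proof}
Let $z=\sqrt{(1-c)/c}\in(1,\infty)$. Substituting $\sinh u$ and $\sin v$ as integration variables, we find
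\[
T_1=\frac{2\arcosh z}{\sqrt{1-c}},\qquad T_2=\frac{4\arsinh(z\sin v_1)}{\sqrt{1-c}} .
\]
The function $z^{-1}\sinh\bigl(\frac1{2k}\arcosh z\bigr)$ takes values in $(0,1)$ and tends to $0$ at both ends of $(1,\infty)$. Choose $v_1$ so that $\sin v_1$ is its maximum. Then $E\ge0$ everywhere, with equality at the point of maximum.
\end{proof}

Let $\chi$ be smooth, supported in $(-2,2)$, and equal to $1$ on $[-1,1]$. For small $\delta>0$ set
\[
E_\delta(c)=\chi\Bigl(\frac{c-c_0}{\delta}\Bigr)E(c),\qquad
h(X)=-\frac1{2\pi}\int_0^\infty E_\delta'(X+s)\,\frac{ds}{\sqrt s}.
\]
The function $h$ is smooth and vanishes for $X\ge c_0+2\delta$. Abel's inversion formula gives
\[
2\int_c^{1/2}\frac{h(X)\,dX}{\sqrt{X-c}}=E_\delta(c).
\]
By Lemma \ref{double}, $E_\delta'=O(\delta)$ and $E_\delta''=O(1)$. Both are supported in an interval of length $4\delta$. Therefore $h=O(\delta^{3/2})$ and $h'=O(\delta^{1/2})$, uniformly in $X$.

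Fix a smooth function $\beta$ equal to $0$ for $X\le c_0/4$ and to $1$ for $X\ge c_0/2$. Take $w=w_0+\beta h$. For this metric $T_1(c)=kT_2(c)$ whenever $|c-c_0|<\delta$. By \eqref{gauss} with $\partial_u=w^{-1}\partial_X$, the curvature of \eqref{liouville} involves only $w$ and $w'$. Hence $K=-1+O(\delta^{1/2})$ on $D$, and we fix $\delta$ so that $|K+1|<\eps$.

Take an orbit with $c=c_0$ that hits the ellipse at $v=0$. It always returns to the ellipse at that point, so it misses the corners. Round the corners away from this orbit by Lemma \ref{round}. All nearby orbits are $n$-periodic, which completes the proof of part (2).

\subsection{Tables filled mostly by periodic orbits}

Take the metric \eqref{metric} with $d=2$, $X=\cos^{-2}2\theta$ and $I=[-\frac\pi{2q},\frac\pi{2q}]$. Fix $0<r_0<r_1<r_2<1$. As $q\to\infty$, the function $A(z)$ tends to $1/(1-z)$ smoothly on $[0,r_2^2]$. So the metrics converge smoothly on a fixed neighborhood of the segment $\{\theta=0,\ |x|\le r_2\}$.

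In the limit metric $x=\tanh v$, and on this segment
\[
(\partial_u^2+\partial_v^2)\log\Lambda=8\cosh^2v-2\cosh^{-2}v>0 .
\]
By \eqref{gauss} the curvature is negative on $I\times[-r_2,r_2]$ for large $q$. The mirrors are strictly convex along their whole length, since $\Lambda$ has positive outward derivative on them.

Choose $C$ so large that the curves $|x|=r_1-C\theta^2$ are strictly convex at $\theta=0$ in the limit metric. For large $q$ we can apply Lemma \ref{round} to $\{\theta\in I,\ |x|\le r_1-C\theta^2\}$. We get a negatively curved, strictly convex disc $\Omega$ containing a $q$-cavity of width $r_0$.

If the rounding is small enough, the length of $\partial\Omega$ tends to $2\int_{-r_1}^{r_1}(1-x^2)^{-1/2}dx<2\pi$. The total measure of the phase space is twice this length, so it is less than $4\pi$ for large $q$. By Proposition \ref{periodic} and \eqref{action}, the periodic points on the two mirrors have measure at least
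\[
2\cdot2\pi\,\mathcal J\big|_{c=r_0^2}=4\pi\Bigl\langle X-\sqrt{X^2-r_0^2X}\Bigr\rangle\longrightarrow4\pi\Bigl(1-\sqrt{1-r_0^2}\Bigr).
\]
Taking $r_0$ close to $1$ proves part (3).

\section{Weyl's conjecture for negatively curved balls}

Theorem \ref{clusters} follows from the next proposition. Indeed, any expansion of the form \eqref{weyl} allows only $o(\lambda^{d-1})$ eigenvalues in $[\lambda^2-C,\lambda^2+C]$.

\begin{proposition}\label{spectral}
Suppose that $\Omega$ contains a $q$-cavity with axis of length $L$, and let
\[
\lambda_k=\frac{\pi}{qL}\Bigl(k+\frac{d-1}2\Bigr).
\]
There is $C$ such that, for all large $k$, the Dirichlet and Neumann Laplacians each have at least $C^{-1}\lambda_k^{d-1}$ eigenvalues in $[\lambda_k^2-C,\lambda_k^2+C]$.
\end{proposition}

The proof is a quasimode construction of the usual kind; compare \cite{cdv,sv}. We use the one-dimensional Bohr--Sommerfeld rule in the following form \cite{olver,yafaev}.

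Let $V$ be a smooth potential on $\R$ tending to $+\infty$. Assume that for $c$ in a compact interval $\Gamma$, the set $\{V\le c\}$ is a segment with $V'\ne0$ at its ends, and put $B(c)=\int\sqrt{(c-V)_+}\,dv$. Let $\lambda$ be large, and let $j$ be an integer such that $\pi(j+\frac12)/\lambda$ lies in a fixed compact subset of the interior of $B(\Gamma)$. Then $-\lambda^{-2}\partial_v^2+V$ has an eigenvalue $c\in\Gamma$ with
\begin{equation}\label{bs}
\lambda B(c)=\pi\bigl(j+\tfrac12\bigr)+O(\lambda^{-1}).
\end{equation}
The normalized eigenfunction and its derivative are $O(\lambda^{-\infty})$ in $L^2$ outside any fixed neighborhood of $\{V\le c\}$. These estimates are uniform over compact smooth families of such potentials which agree outside a compact set.

\begin{proof}[Proof of Proposition \ref{spectral}]
Put $\lambda=\lambda_k$. Constants below do not depend on $k$ or on the indices of the quasimodes.

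\emph{Separation of variables.} Let $du=\sqrt X\,d\theta$, $dv=A\,dr$ and $Y=r^2$. Then
\[
g=(X-Y)(du^2+dv^2)+XY\,d\omega^2 .
\]
For $d\ge3$, let $\Theta$ run through an orthonormal basis of spherical harmonics on $S^{d-2}$. If $\Theta$ has degree $\ell$, set $m=(\ell+\frac{d-3}2)/\lambda$; its eigenvalue is then $\lambda^2m^2-(d-3)^2/4$. For $d=2$, use $x$ in place of $r$ and set $\Theta=1$, $m=0$. Write
\[
\gamma=\frac{d-2}4,\qquad V_m=Y+\frac{m^2}{Y},\qquad Q=\sqrt{X+\frac{m^2}{X}-c}\,.
\]
For $\phi=(XY)^{-\gamma}U(u)W(v)\Theta$ and any $c$, a direct computation gives
\begin{equation}\label{separate}
\begin{split}
(X-Y)(XY)^\gamma(\Delta+\lambda^2)\phi=\Bigl[&(U''+\lambda^2Q^2U)\,W\\
&+U\bigl(W''+\lambda^2(c-V_m)W\bigr)+e\,UW\Bigr]\Theta .
\end{split}
\end{equation}
Here $e(u,v)$ is a fixed function, smooth for $r>0$, and $e=0$ if $d=2$.

\emph{The transversal factor.} Fix $(c_0,m_0)$ with $0<2m_0<c_0<r_0^2$. If $d=2$, take $m_0=0$ and $0<c_0<r_0^2$ instead. For $(c,m)$ near $(c_0,m_0)$, the set $\{V_m\le c\}$ is a single well. Choose a cutoff $\chi(v)$ equal to $1$ near all these wells, with compact support in $0<r<r_0$ (in $|x|<r_0$ if $d=2$). Modify $V_m$ outside the support of $\chi$ to obtain a family of potentials on $\R$ as above, without new wells.

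We have $B=R(c,m)$ for $d\ge3$ and $B=2R(c,0)$ for $d=2$. Consider the pairs $(j,\ell)$ for which $m$ is close to $m_0$ and $\pi j/\lambda$ is close to $B(c_0)$. Each gives a normalized eigenfunction $W$ with an eigenvalue $c$ close to $c_0$. Let $\nu=2j+\ell$ if $d\ge3$, and $\nu=j$ if $d=2$. In both cases \eqref{bs} yields
\[
\lambda\,(2R+\pi m)=\pi\Bigl(\nu+\frac{d-1}2\Bigr)+O(\lambda^{-1}).
\]
By Lemma \ref{identity} and the definition of $\lambda_k$,
\begin{equation}\label{quantize}
\lambda S(c,m)=\pi\,\frac{k-\nu}{q}+O(\lambda^{-1}).
\end{equation}

Keep only the indices with $\nu\equiv k\pmod q$. For $d\ge3$ this leaves at least $C^{-1}\lambda^2$ pairs $(j,\ell)$, each with at least $C^{-1}\lambda^{d-3}$ harmonics. For $d=2$ it leaves at least $C^{-1}\lambda$ values of $j$. In all cases we have at least $C^{-1}\lambda^{d-1}$ functions $W\Theta$. They are orthonormal in $L^2(dv\,d\omega)$, since for fixed $\ell$ the functions $W$ belong to different eigenvalues of one operator.

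\emph{The longitudinal factor.} Note that $\int Q\,du=S$, where the integral runs between the mirrors. Let $\tilde\lambda=\pi(k-\nu)/(qS)$. By \eqref{quantize}, $\tilde\lambda^2=\lambda^2+O(1)$. The phase $\Psi(u)=\tilde\lambda\int Q\,du$, measured from the first mirror, is a multiple of $\pi$ on both mirrors. For the Dirichlet and Neumann problems respectively, take
\[
U=Q^{-1/2}\sin\Psi,\qquad
U=Q^{-1/2}\Bigl(\cos\Psi-\frac{\partial_u\log(X^{-\gamma}Q^{-1/2})}{\tilde\lambda Q}\,\sin\Psi\Bigr).
\]
Then $X^{-\gamma}U$ satisfies the boundary condition exactly. Moreover $U=O(1)$, its $L^2$ norm is bounded below, and $U''+\lambda^2Q^2U=O(1)$.

\emph{Counting.} Let $\phi_i$ be the functions $(XY)^{-\gamma}\chi\,UW\Theta$, extended by zero to $\Omega$. They lie in the domain of the Laplacian. The volume form is $(X-Y)(XY)^{2\gamma}du\,dv\,d\omega$, and $X-Y$ is bounded above and below on the cavity. Hence \eqref{separate}, the decay of $W$, and the orthonormality of the $W\Theta$ give
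\[
\|\phi_i\|\ge C^{-1},\qquad\|(\Delta+\lambda^2)\phi_i\|\le C,\qquad
\Bigl\|\sum_i a_i\phi_i\Bigr\|^2\le C\sum_i|a_i|^2 .
\]
Let $\Pi$ be the spectral projector of $-\Delta$ on $[\lambda^2-2C^2,\lambda^2+2C^2]$. The first two bounds imply $\|\Pi\phi_i\|\ge(2C)^{-1}$. By duality, the third implies $\sum_i|(\psi,\phi_i)|^2\le C$ for every unit vector $\psi$. Summing over an orthonormal basis of the range of $\Pi$, we get
\[
\frac{\#\{\phi_i\}}{4C^2}\le\sum_i\|\Pi\phi_i\|^2\le C\operatorname{rank}\Pi .
\]
Since there are at least $C^{-1}\lambda^{d-1}$ functions $\phi_i$, the proposition follows after enlarging $C$.
\end{proof}

\end{document}
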